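\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\f}{\mathbf f}
\newcommand{\fh}{\widehat{\mathbf f}}
\newcommand{\Bh}{\widehat B}
\newcommand{\bb}{\mathbf b}
\newcommand{\eps}{\varepsilon}
\newcommand{\te}{\tilde e}
\newcommand{\tf}{\tilde f}
\newcommand{\PP}{\mathcal P}
\newcommand{\UU}{\mathcal U}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\val}{val}
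\DeclareMathOperator{\GL}{GL}

\title{The Tits alternative for Artin groups of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Artin group satisfies the Tits alternative in its strong form: a subgroup either contains a nonabelian free group or is virtually free abelian of finite rank.
Subgroups of the second kind are undistorted.
In a pure Artin group, every nonabelian subgroup contains a nonabelian free group.
The proof combines Morse theory on the poset of spherical cosets with the finite-dimensional unitary representations of pure Artin groups that come from quantum groups.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Tits from 1972 says that a linear group in characteristic zero either contains the free group $F_2$ or is virtually solvable \cite{Ti}.
The corresponding question for Artin groups goes back at least to Bestvina \cite{Be}.
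The answer is positive for right-angled and spherical Artin groups, because they are linear (see \cite{CW,Di} for the latter).
Martin and Przytycki settled the groups of FC type \cite{MP}, and Martin the two-dimensional groups \cite{Ma}, after work of Osajda and Przytycki on groups of large type \cite{OP}.
These proofs depend on linearity, or on nonpositively curved cube complexes and $2$-complexes, and so they are confined to special Coxeter diagrams.

Most problems on Artin groups have been attacked in this way, one class at a time.
The dual approach, for instance, solved the word problem, the center problem, and the $K(\pi,1)$ conjecture in the affine case \cite{MS,PS}.
Delucchi, Paolini, and Salvetti carried it out in rank three \cite{DPS}, with a view to theorems that hold for all Artin groups.
Proofs of two such theorems, the $K(\pi,1)$ conjecture and the parabolic intersection conjecture, were recently announced by OpenAI \cite{OA1,OA2}.
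Here we turn to arbitrary subgroups, and prove the Tits alternative with no restriction on the rank or on the labels.

\subsection{The approach}
Let $(W,S)$ be a Coxeter system with $S$ finite, let $A$ be its Artin group, and let $P=\ker(A\to W)$ be the pure Artin group.
Since $W$ is linear, the main difficulty lies in $P$.
We do not look for a single faithful representation.
We use infinitely many finite-dimensional representations of $P$ over $\Q[q^{\pm1}]$, each of which is trivial at $q=1$ and unitary for $q$ on the unit circle close to $1$.
These two properties force a virtually solvable subgroup of the image to be abelian.
Unlike virtual solvability, being abelian can be tested one representation at a time.

The representations are weight spaces of integrable modules over a quantum Kac--Moody algebra $U$.
Most of the work goes into showing that together they detect every element of $P$.
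We pass to an algebra built from infinitely many copies, or \emph{layers}, of the positive half of $U$.
There the images of a generator under $A$ have leading terms, which are sequences of crystal elements.
The lowest layer of the leading term defines a height function on cosets of spherical parabolic subgroups, and Morse theory shows that only the identity fixes the generator.
At $q=1$ the layers can be mapped alternately to the two halves of $U$, and the leading term survives.

\subsection{Contributions}
Denote by $r(W)$ the largest cardinality of a subset of $S$ that generates a finite subgroup of $W$.

\begin{mainthm}[Tits alternative]\label{main1}
Let $A$ be any Artin group of finite rank, and let $H\subseteq A$ be a subgroup that does not contain $F_2$.
\begin{enumerate}[(i)]
\item $H$ has a finite-index subgroup isomorphic to $\Z^k$, where $k\le r(W)$.
\item $H$ is undistorted in $A$.
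\end{enumerate}
\end{mainthm}

\begin{mainthm}[Pure Artin groups]\label{main2}
Every subgroup of $P$ is abelian or contains $F_2$.
\end{mainthm}

The subgroups are not assumed to be finitely generated.
The classes mentioned above include all groups of rank three, but they leave out, for example, the affine groups $\tilde E_n$ and the compact hyperbolic groups of rank four.
We know of no earlier proof of the alternative for general Artin groups, even with ``virtually solvable'' in place of (i).
For pure braid groups, Leininger and Margalit proved more than Main Theorem~\ref{main2}: two elements either commute or generate a free group \cite{LM}.
We do not obtain this sharper statement.

Several ideas in the proof come from elsewhere.
Harmonic heights are borrowed from \cite{OA1}, and Sections~\ref{sec:poset} and~\ref{sec:morse} develop that idea for crystals.
The argument also gives the contractibility of the poset of spherical cosets, which is the $K(\pi,1)$ conjecture.
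We claim no priority for this, and include it so that no statement of \cite{OA1} has to be assumed.
Reading divisibility from an extreme layer is due to Brav and Thomas \cite{BT}, and our convex functions are modeled on support functions of Mirkovi\'c--Vilonen polytopes \cite{BKT}.
The layered algebra and its symmetries are due to Hernandez and Leclerc \cite{HL} and to Kashiwara, Kim, Oh, and Park \cite{KKOP1,KKOP2,KKOP3}.
The use of unitarity and of the expansion at $q=1$ follows Squier \cite{Sq} and Marin \cite{Mar}.

\subsection{Structure}
Section~\ref{sec:prelim} collects what we need on Artin groups, quantum groups, and crystals.
In Section~\ref{sec:layers}, we study leading terms and their lowest layer.
In Section~\ref{sec:poset}, we filter the poset of spherical cosets and define heights.
Section~\ref{sec:morse} contains the Morse argument, whose outcome is Theorem~\ref{thm:morse}.
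In Section~\ref{sec:reps}, we construct the representations of $P$ (Theorem~\ref{thm:reps}).
The main theorems are deduced in Section~\ref{sec:consequences}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Coxeter and Artin groups}\label{sec:artin}
Let $m(s,t)$ be the labels of $(W,S)$, and let $C$ be the matrix with entries $C_{st}=-2\cos(\pi/m(s,t))$, equal to $-2$ if $m(s,t)=\infty$.
The group $W$ acts on $\R^S$ by $s(x)=x-(Cx)_se_s$, where $(e_s)$ is the standard basis.
Inequalities between vectors are meant coordinatewise.
A subset $J\subseteq S$ is \emph{spherical} if $W_J$ is finite.
This happens exactly when the submatrix $C_J$ is positive definite, and then $C_J^{-1}$ has nonnegative entries.

Write $A^+$ for the submonoid of $A$ generated by $S$, and $\ell(g)$ for the word length of $g\in A$.
The subgroup $A_J$ generated by $J$ is the Artin group of $W_J$ \cite{vdL}.
For spherical $J$ we use the following classical facts \cite{BS,De}.
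Every coset of $A_J$ is a lattice for the order in which $a\preceq a'$ means $a^{-1}a'\in A_J^+$.
The cosets of $A_{J'}$ inside it, for $J'\subseteq J$, are sublattices that contain the interval between any two of their comparable elements.
Let $\underline w\in A_J^+$ be the lift of a reduced word for $w\in W_J$, and let $\Delta_J$ be the lift of the longest element $w_0$.
Then $\Delta_J$ is the left and right least common multiple of $J$, right multiplication by $\Delta_J$ is a lattice automorphism, and $[a,a\Delta_J]=\{a\underline w\mid w\in W_J\}$.

Let $\PP$ be the poset of all cosets $aA_J$ with $J$ spherical, ordered by inclusion.
We call $J$ the \emph{type} of the coset, and we identify posets with their order complexes.
The poset $\PP$ is connected because $S$ generates $A$.
If it is contractible, then the $K(\pi,1)$ conjecture holds and $A$ has cohomological dimension $r(W)$ \cite{CD1,CD2}.

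\subsection{Quantum groups}
We follow \cite{Lu}, whose parameter $v$ is our $q^{-1}$.
Let $\Gamma$ be a finite simple graph with vertex set $I$, viewed as a simply laced Dynkin diagram.
Its simple roots $\alpha_i$ are taken to be linearly independent.
Thus $(\alpha_i,\alpha_i)=2$, and for $i\ne j$ the number $(\alpha_i,\alpha_j)$ is $-1$ or $0$ according as $i$ and $j$ are adjacent or not.

Let $\f$ be the $\Q(q)$-algebra with generators $\theta_i$ and the quantum Serre relations.
It is graded by the weight $|\theta_i|=\alpha_i$.
Define $\partial_i,\partial_i^*\colon\f\to\f$ by $\partial_i\theta_j=\partial_i^*\theta_j=\delta_{ij}$ and
\begin{align*}
\partial_i(zz')&=\partial_i(z)z'+q^{-(\alpha_i,|z|)}z\,\partial_i(z'),\\
\partial_i^*(zz')&=q^{-(\alpha_i,|z'|)}\partial_i^*(z)z'+z\,\partial_i^*(z').
\end{align*}
For adjacent $i,j$, put $\langle ij\rangle=(\theta_i\theta_j-q\theta_j\theta_i)/(1-q^2)$.

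Let $U$ be the quantum group with generators $E_i,F_i,K_i^{\pm1}$.
We embed $\f$ in $U$ in two ways, $z\mapsto z^\pm$, normalized by $\theta_i^+=(1-q^2)E_i$ and $\theta_i^-=(q-q^{-1})F_i$.
Multiplication identifies $U$ with $\f^-\otimes\Q(q)[K_i^{\pm1}]\otimes\f^+$.
Let $T_i$ be Lusztig's automorphism $T''_{i,1}$ of $U$.
We need the following facts \cite[Chapters 37--40]{Lu}.

\begin{enumerate}[(Q1)]
\item The $T_i$ satisfy the braid relations of $\Gamma$. They send each $K_j$ to a Laurent monomial in the $K$'s, and
\[ T_i(\theta_i^+)=q\,\theta_i^-K_i,\qquad T_i(\theta_i^-)=q^{-1}K_i^{-1}\theta_i^+. \]
\item The algebra $\ker\partial_i$ is generated by the $\theta_j$ with $j\neq i$ and the $\langle ji\rangle$. There is an isomorphism $\tau_i\colon\ker\partial_i\to\ker\partial_i^*$ with $T_i(z^\pm)=\tau_i(z)^\pm$. It maps $\langle ji\rangle\mapsto\theta_j\mapsto\langle ij\rangle$ for $j$ adjacent to $i$, and fixes the other $\theta_j$. Moreover, $T_i(z^+)\in\f^+$ only if $z\in\ker\partial_i$, and $T_i^{-1}(z^+)\in\f^+$ only if $z\in\ker\partial_i^*$.
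\item If $s_{i_1}\dotsm s_{i_r}s_j$ is reduced and $e=\pm1$, then $T_{i_1}^e\dotsm T_{i_r}^e(E_j)\in\f^+$. This element is $E_l$ if $s_{i_1}\dotsm s_{i_r}\alpha_j=\alpha_l$.
\end{enumerate}

\subsection{Crystals}
Let $B=B(\infty)$ be the crystal of $\f$.
It has operators $\te_i,\tf_i$, string lengths $\eps_i$, and starred versions of these.
Write $|b|\ge0$ for the weight of $b$, so that $\tf_i$ adds $\alpha_i$, and write $1$ for the element of weight zero.
Every $b\ne1$ has $\eps_i(b)>0$ for some $i$ in the support of $|b|$, and the same holds for $\eps_i^*$.
Let $\{G(b)\}_{b\in B}$ be the upper global (dual canonical) basis of $\f$, normalized by $G(\tf_i1)=\theta_i$.
The next facts are due to Kashiwara, Lusztig, and Saito \cite{K91,K93,Lu96,Sa,KS}; see \cite{Ki} for an account in terms of the dual basis.

\begin{enumerate}[(B1)]
\item Each $G(b)$ is fixed by the $\Q$-linear map $\psi$ with $\psi(q)=q^{-1}$, $\psi(\theta_i)=\theta_i$, and $\psi(zz')=q^{(|z|,|z'|)}\psi(z')\psi(z)$.
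\item If $\eps_i(b)>0$, then $G(\te_ib)$ occurs in $\partial_iG(b)$ with a nonzero coefficient.
\item Let $L=\bigoplus_b\Z[q]G(b)$. The elements $q^{n(n-1)/2}\theta_i^nG(b)$, for $n\ge0$ and $\eps_i(b)=0$, form a basis of $L$ and are congruent to $G(\tf_i^{\,n}b)$ modulo $qL$. The same holds for $q^{n(n-1)/2}G(b)\theta_i^n$, with $\eps_i^*$ and $\tf_i^*$.
\item If $\eps_i(b)=0$, then $G(b)\in\ker\partial_i$ and $\tau_iG(b)=G(\sigma_ib)$. Here
\[ \sigma_ib=\tf_i^{\;\eps_i^*(b)-(\alpha_i,|b|)}\,(\te_i^*)^{\eps_i^*(b)}\,b \]
defines a bijection from $\{\eps_i=0\}$ onto $\{\eps_i^*=0\}$.
\item If $\eps_i^*(b)=0$, then $\eps_i(b)\ge(\alpha_i,|b|)$, and $\eps_i^*(\te_ib)=0$ whenever $\eps_i(b)>0$.
\end{enumerate}

Put $R_ib=\sigma_i(\te_i^{\,\eps_i(b)}b)$.
Then $R_i\te_ib=R_ib$ whenever $\eps_i(b)>0$, and
\begin{equation}\label{eq:weightR}
|R_ib|=s_i|b|+\eps_i(b)\,\alpha_i.
\end{equation}

\subsection{The bosonic extension}
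The algebra $\fh$ is generated by copies $\f[k]$ of $\f$, called \emph{layers}, for $k\in\Z$.
Write $z[k]$ for the copy of $z$ in layer $k$.
The relations between layers $k<l$ are
\[
\theta_i[k]\,\theta_j[l]=q^{(-1)^{l-k+1}(\alpha_i,\alpha_j)}\,\theta_j[l]\,\theta_i[k]+\delta_{ij}\delta_{l,k+1}\,q(1-q^2).
\]
It is graded by $\wt\theta_i[k]=(-1)^k\alpha_i$.
Induction on the weight of $z$ gives
\begin{equation}\label{eq:commutator}
z[0]\,\theta_i[1]-q^{(\alpha_i,|z|)}\,\theta_i[1]\,z[0]=q^{(\alpha_i,|z|)-1}(1-q^2)\,(\partial_iz)[0].
\end{equation}
In a product $\prod_kz_k[k]$, almost all factors are $1$, and $k$ always \emph{decreases} from left to right.

\begin{theorem}[\cite{HL,KKOP1,KKOP2,KKOP3}]\label{thm:bosonic}
The map $\bigotimes_kz_k\mapsto\prod_kz_k[k]$ is a linear isomorphism from the restricted tensor product $\bigotimes_k\f$ onto $\fh$.
There are automorphisms $T_i$ of $\fh$, satisfying the braid relations, such that $T_i(\theta_i[k])=\theta_i[k+1]$ and $T_i(z[k])=\tau_i(z)[k]$ for $z\in\ker\partial_i$.
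\end{theorem}

Our generators are $q^{1/2}$ times those of the references.
The statement about $T_i$ can also be checked on generators, using (Q2) and \eqref{eq:commutator} for the defining relations and (Q3) for the braid relations.
For $z_k\in\ker\partial_i$ it gives
\begin{equation}\label{eq:shift}
T_i\Bigl(\prod_k(\theta_i^{n_k}z_k)[k]\Bigr)=\prod_k\bigl(\tau_i(z_k)\,\theta_i^{n_{k-1}}\bigr)[k].
\end{equation}

\subsection{Unfolding}\label{sec:unfolding}
We now choose $\Gamma$ in terms of $(W,S)$.
Unfoldings of this kind appear in \cite{Cr,Pa}; ours is modeled on the one in \cite{HeL}.

For every two-element subset $e=\{s,t\}$ of $S$, let $\Gamma_e$ be a path with $m(s,t)-1$ vertices, or a $4$-cycle if $m(s,t)=\infty$.
Its adjacency matrix has a positive eigenvector $d_e$ with eigenvalue $-C_{st}$.
Let $\Omega$ be the product of the vertex sets of all the $\Gamma_e$, and put $I_s=\{s\}\times\Omega$.
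Join $(s,u)$ to $(t,u')$, for $s\ne t$, if $u$ and $u'$ are adjacent in the coordinate $\{s,t\}$ and equal in all others.
Finally, add a vertex $\star$ and join it to all other vertices.
This is the graph $\Gamma$ for the rest of the paper.
Write $I_J=\bigcup_{s\in J}I_s$.

Each $I_s$ spans no edges, and $I_s\cup I_t$ spans a disjoint union of copies of $\Gamma_{\{s,t\}}$.
The positive numbers $d_{(s,u)}=\prod_ed_e(u_e)$ satisfy
\begin{equation}\label{eq:PF}
\sum_{i\in I_s}d_i\,(\alpha_i,\alpha_j)=C_{st}\,d_j\qquad(j\in I_t).
\end{equation}
Put $T_s=\prod_{i\in I_s}T_i$.
If $m=m(s,t)<\infty$, then $I_s\cup I_t$ has Coxeter number $m$.
Hence both alternating products of $m$ factors $T_s,T_t$ follow reduced words for the longest element of type $I_s\cup I_t$.
Whenever operators $T_i$ satisfy the braid relations of $\Gamma$, we therefore get a \emph{right} action of $A$ by $z\cdot s=T_s(z)$.

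\section{Leading terms and layers}\label{sec:layers}

\subsection{Sequences of crystal elements}
Let $\Bh$ be the set of sequences $\bb=(b_k)_{k\in\Z}$ in $B$ with almost all terms equal to $1$.
The elements $M(\bb)=\prod_kG(b_k)[k]$ form a basis of $\fh$.
Let $\widehat L$ be their $\Z[q]$-span.
By \eqref{eq:shift}, (B3), and (B4), the automorphism $T_i$ maps one basis of $\widehat L$ onto another.
Moreover $T_iM(\bb)\equiv M(T_i\bb)$ modulo $q\widehat L$, where
\begin{equation}\label{eq:crystal-action}
(T_i\bb)_k=(\tf_i^*)^{\eps_i(b_{k-1})}R_ib_k.
\end{equation}
So these permutations of $\Bh$ satisfy the braid relations; compare \cite{Pk}.

Let $\Bh_{\ge m}$ and $\Bh_{\le m}$ consist of the sequences supported in the layers $\ge m$ and $\le m$.
Let $b[0]$ be the sequence with $b$ in layer $0$ and $1$ elsewhere.
Formula \eqref{eq:crystal-action} has the following immediate consequences.
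\begin{enumerate}[(L1)]
\item $T_i$ changes each $|b_k|$ by a multiple of $\alpha_i$.
\item Let $\bb\in\Bh_{\ge m}$. Then $T_i\bb\in\Bh_{\ge m}$, and its layer $m$ is $R_ib_m$. Also, $T_i^{-1}\bb\in\Bh_{\ge m}$ if and only if $\eps_i^*(b_m)=0$.
\item Let $\bb\in\Bh_{\le m}$. Then $T_i^{-1}\bb\in\Bh_{\le m}$. Also, $T_i\bb\in\Bh_{\le m}$ if and only if $\eps_i(b_m)=0$.
\end{enumerate}

The \emph{degree} of $\bb$ is the sequence $(|b_k|)_k$.
Degrees are compared in each layer and in each simple root.
An element of $\fh$ has \emph{leading term} $\bb$ if it equals $M(\bb)$ plus a combination of elements $M(\bb')$ of strictly smaller degree.
The next lemma is the part of the global basis theory of \cite{KKOP2,KKOP3} that we need, and we prove it directly.

\begin{lemma}\label{lem:leading}
For $b\in B$ and $a\in A$, the element $G(b)[0]\cdot a$ has leading term $b[0]\cdot a$.
\end{lemma}

\begin{proof}
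The defining relations allow us to extend $\psi$ to $\fh$, fixing every $\theta_i[k]$ and satisfying $\psi(zz')=q^{(\wt z,\wt z')}\psi(z')\psi(z)$.
It commutes with $T_i$, because $T_i$ acts on weights by $s_i$ and sends the generators to $\psi$-fixed elements.
When we put the factors of $\psi M(\bb)$ back in decreasing order, the powers of $q$ cancel, and the constant terms of the relations only remove letters.
Hence $\psi M(\bb)$ has leading term $\bb$.

The element $G(b)[0]\cdot a$ is fixed by $\psi$, lies in $\widehat L$, and is congruent to $M(b[0]\cdot a)$ modulo $q\widehat L$.
Suppose that $M(\bb')$ occurs in it and has maximal degree among those that occur.
Its coefficient lies in $\Z[q]$ and is invariant under $q\mapsto q^{-1}$, so it is a nonzero constant.
Therefore $\bb'=b[0]\cdot a$ and the coefficient is $1$.
\end{proof}

\subsection{The lowest layer}
By (L2), the monoid $A^+$ acts on $B$ on the right, by $b*s=\bigl(\prod_{i\in I_s}R_i\bigr)b$.
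Thus $b*p$ is the layer $0$ of $b[0]\cdot p$.

\begin{lemma}[Monotonicity]\label{lem:monotone}
Let $b\in B$ and $p\in A^+$.
\begin{enumerate}[(a)]
\item If $\eps_j(b)>0$, then $|(\te_jb)*p|\le|b*p|$.
\item If $\eps_i^*(b)=0$ for all $i\in I_s$, then $|b*p|\le|b*sp|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\beta=|b*p|$, and let $N$ be the span of the $M(\bb)$ with $\bb\in\Bh_{\ge0}$ and $|b_0|\le\beta$.
This space is stable under left and right multiplication by the subalgebra generated by the layers $\ge1$.
That subalgebra contains $\theta_j[1]\cdot p$, and $N$ contains $G(b)[0]\cdot p$ by Lemma~\ref{lem:leading}.
So \eqref{eq:commutator} gives $(\partial_jG(b))[0]\cdot p\in N$.

Suppose that some $G(b')$ occurring in $\partial_jG(b)$ has $|b'*p|\not\le\beta$.
Among these, choose one for which $b'[0]\cdot p$ has maximal degree.
By Lemma~\ref{lem:leading}, the term $M(b'[0]\cdot p)$ cannot cancel in $(\partial_jG(b))[0]\cdot p$, which is a contradiction.
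Now apply (B2).

(b) By (B4) and (B5), we have $R_ib=\tf_i^{\,n}b$ with $n=\eps_i(b)-(\alpha_i,|b|)\ge0$.
For $i'\in I_s\setminus\{i\}$ we still have $\eps_{i'}^*(R_ib)=0$, by (L2) and because $T_i$ commutes with $T_{i'}$.
Hence $b$ is obtained from $b*s$ by applying operators $\te_i$, and (a) applies.
\end{proof}

\begin{lemma}\label{lem:confluence}
Let $I'\subseteq I$ be of finite type, and let $T_\Delta$ be the product of the $T_j$ along a reduced word for its longest element.
\begin{enumerate}[(a)]
\item If $\bb$ and all $T_j^{-1}\bb$, for $j\in I'$, lie in $\Bh_{\ge m}$, then so does $T_\Delta^{-1}\bb$.
\item If $\bb$ and all $T_j\bb$, for $j\in I'$, lie in $\Bh_{\le m}$, then so does $T_\Delta\bb$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j\mapsto\bar\jmath$ be the involution of $I'$ induced by the longest element.
By (Q2) and (Q3), we have $T_\Delta\theta_j[k]=\theta_{\bar\jmath}[k+1]$ for $j\in I'$, and $T_\Delta^{\pm1}\theta_j[k]\in\f[k]$ for $j\notin I'$.
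Hence $T_\Delta^{-1}\Bh_{\ge m}\subseteq\Bh_{\ge m-1}$ and $T_\Delta\Bh_{\le m}\subseteq\Bh_{\le m+1}$.

For (a), put $\bb'=T_\Delta^{-1}\bb\in\Bh_{\ge m-1}$.
For $j\in I'$, the sequence $T_j^{-1}\bb'=T_\Delta^{-1}T_{\bar\jmath}^{-1}\bb$ also lies in $\Bh_{\ge m-1}$.
So $\eps_j^*(b'_{m-1})=0$ by (L2).
But $|b'_{m-1}|$ is supported on $I'$ by (L1), and therefore $b'_{m-1}=1$.
Part (b) is proved in the same way, with layer $m+1$ and (L3).
\end{proof}

Since the $T_i$ with $i\in I_s$ commute, (L2) and (L3) turn this into a statement about $A$.

\begin{corollary}\label{cor:confluence}
Let $s\ne t$ with $m(s,t)<\infty$.
If $\bb\cdot s^{-1}$ and $\bb\cdot t^{-1}$ lie in $\Bh_{\ge m}$, then so does $\bb\cdot\Delta_{\{s,t\}}^{-1}$.
If $\bb\cdot s$ and $\bb\cdot t$ lie in $\Bh_{\le m}$, then so does $\bb\cdot\Delta_{\{s,t\}}$.
\end{corollary}

\section{The poset of spherical cosets and its subposets}\label{sec:poset}

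Let $X=(\tf_\star1)[0]\in\Bh$, so that $M(X)=\theta_\star[0]$.
For $m\le0$, put
\[
\UU_m=\{a\in A\mid X\cdot a\in\Bh_{\ge m}\},\qquad
\PP_m=\{c\in\PP\mid c\cap\UU_m\ne\varnothing\}.
\]
Then $\PP_0\subseteq\PP_{-1}\subseteq\dotsb$, and the union is $\PP$.
We fix $m$ and call the elements of $\PP_m$ \emph{cells}.
The \emph{faces} and \emph{cofaces} of a cell are the strictly smaller and strictly larger cells.
For $a\in\UU_m$, let $b(a)$ be the layer $m$ of $X\cdot a$.
By (L2), for $p\in A^+$ we have $ap\in\UU_m$ and $b(ap)=b(a)*p$.

\begin{lemma}\label{lem:bounds}
Let $c$ be a cell of type $J$.
Every finite subset of $c\cap\UU_m$ has an upper bound and a lower bound in $c\cap\UU_m$.
The coefficients of $|b(a)|$ outside $I_J$ are the same for all $a\in c\cap\UU_m$.
\end{lemma}

\begin{proof}
An upper bound in $c$ automatically lies in $\UU_m$, and the last claim then follows from (L1).
Choose $g\in c$ below the given subset, and let $\mathcal V=\UU_m\cap gA_J^+$.
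Consider the moves $a\to as^{-1}$, for $s\in J$, between elements of $\mathcal V$.
Every sequence of moves terminates.
If $as^{-1},at^{-1}\in\mathcal V$, then $a\Delta_{\{s,t\}}^{-1}$ lies in $\UU_m$ by Corollary~\ref{cor:confluence}, and in $gA_J^+$ because $\Delta_{\{s,t\}}$ is a least common multiple.
By Newman's diamond lemma, each element of $\mathcal V$ leads to a unique terminal element.
Any two elements of $\mathcal V$ are reached from a common upper bound, so they lead to the same one.
\end{proof}

\subsection{Heights}
For $b\in B$, define $x(b)\in\R_{\ge0}^S$ by $x_s(b)=\sum_{i\in I_s}d_i|b|_i$, where $|b|_i$ is the coefficient of $\alpha_i$.
Abbreviate $x(b(a))$ to $x(a)$.
Define $\kappa\in\R^S$ by $\kappa_s=\sum_{i\in I_s}d_i$ if $m=0$, and $\kappa=0$ if $m<0$.
The coefficient of $\alpha_\star$ in $|b(a)|$ is $1$ if $m=0$ and $0$ otherwise.
For every $b$ with this coefficient, \eqref{eq:weightR} and \eqref{eq:PF} give
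\begin{equation}\label{eq:step}
x(b*s)=x(b)-\bigl(Cx(b)-\kappa\bigr)_s\,e_s+\eps\,e_s\quad\text{for some }\eps\ge0.
\end{equation}
Here $\eps=0$ if $b[0]\cdot s\in\Bh_{\le0}$.

\begin{definition}
Let $c$ be a cell of type $J$, and let $a\in c\cap\UU_m$.
The \emph{harmonic vector} $x(c)\in\R^S$ is determined by
\[ x_t(c)=x_t(a)\quad(t\notin J),\qquad (Cx(c))_s=\kappa_s\quad(s\in J). \]
The \emph{height} of $c$ is $h(c)=\sum_{s\in S}x_s(c)$.
\end{definition}

This does not depend on $a$, by Lemma~\ref{lem:bounds}.
Since $C_J^{-1}$ has nonnegative entries, we have $x(c)\ge0$.
For the same reason, the heights lie in a finitely generated submonoid of $\R_{\ge0}$, so only finitely many of them lie below any given bound.

\subsection{Convex functions}
Fix a cell $c$ of type $J\ne\varnothing$.
Consider the elements $b\in B$ whose weight agrees outside $I_J$ with that of $b(a)$, for $a\in c\cap\UU_m$.
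For these, put $y(b)=x(b)-x(c)\in\R^J$.
Then \eqref{eq:step} reads
\begin{equation}\label{eq:ystep}
y(b*s)=s(y(b))+\eps\,e_s\qquad(s\in J,\ \eps\ge0).
\end{equation}
For $w\in W_J$, put $v_w=w(y(b*\underline w))$, and let $\Pi_b$ be the convex hull of the $v_w$.
Let $D\subseteq(\R^J)^*$ be the cone of linear forms that are nonnegative on all $e_s$.
Its translates $wD$ are the chambers of the Coxeter fan.
The half-space $\{\xi(e_s)\ge0\}$ is the union of the $wD$ with $sw>w$.
Let $F_b(\xi)=\max_w\xi(v_w)$ be the support function of $\Pi_b$.
When $b=b(a)$, we write $y(a)$, $\Pi_a$, and $F_a$.

\begin{lemma}\label{lem:convex}\strut
\begin{enumerate}[(a)]
\item $F_b(w\xi)=\xi\bigl(y(b*\underline w)\bigr)$ for $\xi\in D$ and $w\in W_J$.
\item If $s\in J$ and $a,as^{-1}\in c\cap\UU_m$, then $F_a(\xi)\le F_a(s\xi)$ whenever $\xi(e_s)\ge0$.
\item The linear space parallel to the affine hull of $\Pi_b$ is spanned by some of the $e_s$.
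\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $ws>w$, then \eqref{eq:ystep} gives
\begin{equation}\label{eq:edge}
v_{ws}=v_w-\eps\,w(e_s),\qquad\eps\ge0.
\end{equation}
Hence the function equal to $\xi(v_w)$ on $wD$ is well defined, continuous, and convex across every wall.
It is therefore convex, and equal to the maximum of its linear pieces.

(b) By (L2), we have $\eps_i^*(b(a))=0$ for $i\in I_s$.
If $sw>w$, Lemma~\ref{lem:monotone}(b) gives $y(a\underline w)\le y(a\,\underline{sw})$.
Now use (a).

(c) Apply operators $\te_j$, with $j\in I_J$, to $b$ until we reach an element $b'$ on which all these $\eps_j$ vanish.
Let $J_0$ be the set of $s$ such that an index in $I_s$ was used.
By (a) and Lemma~\ref{lem:monotone}(a), every element $b''$ along the way has $F_{b''}\le F_b$.
Thus $y(b'')\in\Pi_{b''}\subseteq\Pi_b$, and so $e_s$ is parallel to $\Pi_b$ for every $s\in J_0$.

Next consider the set $E=\{w\in W_J\mid b'[0]\cdot\underline w\in\Bh_{\le0}\}$.
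It is closed under prefixes by (L3), and it contains $J$ by Lemma~\ref{lem:confluence}(b).
By Corollary~\ref{cor:confluence} and the diamond lemma, it has a unique maximal element in the weak order.
This must be $w_0$.
So all the numbers $\eps$ in \eqref{eq:edge} vanish for $b'$, and $w_0(y(b'*\Delta_J))=y(b')$.
Also $b*\Delta_J=b'*\Delta_J$, because the action of $\Delta_J$ can start with any $R_j$ for $j\in I_J$.
Therefore $v_1-v_{w_0}=y(b)-y(b')$ is supported on $J_0$.
By \eqref{eq:edge} we have $v_1\ge v_w\ge v_{w_0}$, so every $v_1-v_w$ is supported on $J_0$.
\end{proof}

\subsection{Apartments}\label{sec:apartments}
For $a\in c\cap\UU_m$, define the \emph{apartment}
\[ \Sigma_a=\{a\underline wA_{J'}\mid w\in W_J,\ J'\subsetneq J\}. \]
The apartments are upward closed subsets of the poset of faces of $c$, and they cover it.
Projecting to $W$ shows that $\Sigma_a$ is isomorphic to the poset of cosets $wW_{J'}$.

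For $J'\subsetneq J$, let $\xi_{J'}$ be the $W_{J'}$-average of the form that sums the coordinates on $\R^J$.
It vanishes on $e_s$ for $s\in J'$ and is positive on the other $e_s$.
So the rays through the $w\xi_{J'}$ define a barycentric subdivision of the Coxeter fan, and this realizes $\Sigma_a$ as the sphere of rays in $(\R^J)^*$.
For the face $c'=a\underline wA_{J'}$, the vector $x(c')-x(c)$ is the $W_{J'}$-average of $y(a\underline w)$.
Hence
\begin{equation}\label{eq:height}
h(c')-h(c)=\xi_{J'}\bigl(y(a\underline w)\bigr)=F_a(w\xi_{J'}).
\end{equation}
Let $\LL$ and $\NN$ be the posets of faces of $c$ of height $<h(c)$ and $\le h(c)$, respectively.
Put $\LL_a=\LL\cap\Sigma_a$ and $\NN_a=\NN\cap\Sigma_a$.
The function $F_a$ is linear on each cone of the subdivision.
Shrinking the coordinates of the remaining vertices to zero gives homotopy equivalences
\begin{equation}\label{eq:cones}
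\LL_a\simeq\{F_a<0\},\qquad\NN_a\simeq\{F_a\le0\}\setminus\{0\},
\end{equation}
and these restrict to every subcomplex of $\Sigma_a$.

Let $\Sigma_a^s$ be the hemisphere $\{\xi(e_s)\ge0\}$, which consists of the $a\underline wA_{J'}$ with $sw>w$.
If $as^{-1}\in\UU_m$, then $\Sigma_a^s\subseteq\Sigma_{as^{-1}}$.
In this case, Lemma~\ref{lem:convex}(b) says that folding $\Sigma_a$ onto $\Sigma_a^s$ does not increase heights.

\section{Morse theory for the height function}\label{sec:morse}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:morse}
If $a\in A$ and $X\cdot a=X$, then $a=1$.
Moreover, $\PP$ is contractible.
\end{theorem}

Call a cell \emph{critical} if none of its faces and cofaces has smaller height.
We study cofaces, then faces, and then cells of equal height.

\subsection{Cofaces}

\begin{lemma}\label{lem:cofaces}
Let $c$ be a cell of type $J$.
Put $\delta=Cx(c)-\kappa$ and $S_+=\{s\mid\delta_s>0\}$.
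Then $c$ has a coface of smaller height if and only if $S_+\ne\varnothing$.
In this case, its cofaces of height at most $h(c)$ form a contractible poset.
\end{lemma}

\begin{proof}
There is one coface $c_K$ for each spherical $K\supsetneq J$.
The vector $x(c)-x(c_K)$ is supported on $K$, where it equals $C_K^{-1}\delta|_K$.
So $h(c)-h(c_K)$ is a combination of the $\delta_s$, for $s\in K\setminus J$, with positive coefficients.

Suppose that $K$ is spherical and $\delta\ge0$ on $K$.
We claim that $K\cup S_+$ is spherical.
Let $K'$ be a connected component of its Coxeter diagram that meets $S_+$, and let $x'=x(c)|_{K'}\ge0$.
Then $C_{K'}x'\ge\delta|_{K'}$ is nonnegative and nonzero.
By the Perron--Frobenius theorem, the smallest eigenvalue of $C_{K'}$ has a positive eigenvector.
Pairing it with $C_{K'}x'$ shows that this eigenvalue is positive, which proves the claim.

Taking $K=J$ gives the first assertion.
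For the second, let $K^+=\{s\in K\mid\delta_s\ge0\}$.
The order-preserving maps
\[ K\supseteq K^+\subseteq K^+\cup S_+\supseteq J\cup S_+ \]
stay within the poset in question, and so they contract it.
\end{proof}

\subsection{Faces}
We keep the notation of Section~\ref{sec:apartments}.

\begin{lemma}\label{lem:lower}
The poset $\LL$ is empty or contractible.
If it is nonempty, then every $a\in c\cap\UU_m$ lies above some $a_0\in c\cap\UU_m$ with $\LL_{a_0}\ne\varnothing$.
\end{lemma}

\begin{proof}
Each $\LL_a$ is empty or contractible, by \eqref{eq:cones} and convexity.
Fix $a_0\in c\cap\UU_m$.
We show that the inclusion of $\LL_{a_0}$ in $\bigcup_{a\succeq a_0}\LL_a$ is a homotopy equivalence.
Both claims then follow from Lemma~\ref{lem:bounds}.

List the elements $a\succeq a_0$ by nondecreasing length of $a_0^{-1}a$.
Let $a\ne a_0$, and put $J_a=\{s\in J\mid as^{-1}\succeq a_0\}$.
We claim that $\Sigma_a$ meets the earlier apartments exactly in $\bigcup_{s\in J_a}\Sigma_a^s$.
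Indeed, suppose that a face contains $u\in[a,a\Delta_J]$ and $u'\in[a',a'\Delta_J]$, with $a'$ earlier than $a$.
Then $a_0\preceq a\wedge a'\ne a$, so $a\wedge a'\preceq as^{-1}$ for some $s\in J_a$.
The element $(u\wedge u')\vee a$ lies between $u\wedge u'$ and $u$, and hence it belongs to the face.
It also lies in $[a,as^{-1}\Delta_J]$, so it has the form $a\underline w$ with $sw>w$.
This proves the claim.

Suppose that $\LL_a\ne\varnothing$, and choose $w$ of minimal length such that $F_a$ is negative at some $\xi\in wD$.
By Lemma~\ref{lem:convex}(b), we have $\xi(e_s)\ge0$ for all $s\in J_a$.
The part of $\{F_a<0\}$ that lies in the union of these half-spaces is then star-shaped about $\xi$.
So $\LL_a$ is a contractible complex attached along a contractible subcomplex.
\end{proof}

\begin{lemma}\label{lem:level}
If $\LL\ne\varnothing$, then every connected component of $\NN$ meets $\LL$.
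\end{lemma}

\begin{proof}
By Lemma~\ref{lem:lower}, it suffices to fix $a_0$ with $\LL_{a_0}\ne\varnothing$ and to connect every element of $\NN_a$ to $\LL$, for $a\succeq a_0$.
We use induction on the length of $a_0^{-1}a$, and assume that $\NN_a\ne\varnothing$.
The set $Z_a=\{F_a\le0\}$ is a convex cone, so $\NN_a$ is connected unless $Z_a$ is a line.
Since $F_{a_0}$ takes a negative value and $F_{a_0}(\xi)+F_{a_0}(-\xi)\ge0$, the cone $Z_{a_0}$ is not a line.
This settles the case $a=a_0$.

Otherwise, choose $s$ with $as^{-1}\succeq a_0$.
By folding, $\NN_a$ meets $\Sigma_a^s\subseteq\Sigma_{as^{-1}}$.
So we are done by induction, unless $Z_a$ is a line $\R\xi$ with $\xi(e_s)<0$.

In that case $s\xi\in Z_a$, which forces $s\xi=-\xi$.
The polytope $\Pi_a$ lies in $\ker\xi$.
Its affine hull is all of $\ker\xi$, because a form that is constant on $\Pi_a$ belongs to $Z_a$ up to sign.
By Lemma~\ref{lem:convex}(c), the orthogonal complement $\ker\xi$ of $e_s$ is spanned by the other $e_t$.
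Thus $s$ commutes with every element of $J'=J\setminus\{s\}$.

Write $a=a_0s^np$ with $n\ge1$ and $p\in A_{J'}^+$, and put $\eta_k=y_s(a_0s^k)$.
Then $\NN_a$ consists of the two faces $a_0s^nA_{J'}$ and $a_0s^{n+1}A_{J'}$, and $\eta_n=\eta_{n+1}=0$.
We have $\eta_k\le\eta_{k+1}$ for $k\ge1$ by Lemma~\ref{lem:monotone}(b), and $\eta_k+\eta_{k+1}\ge0$ for $k\ge0$ by \eqref{eq:ystep}.
It follows that $\eta_k\ge0$ for all $k\ge0$.
Since $F_{a_0}$ takes a negative value, there are $w\in W_{J'}$ and $t\in J'$ with $y_t(a_0\underline w)<0$.
For $k=n,n+1$, the element $a_0s^k\underline w=a_0\underline ws^k$ then has $y_s=0$ and $y_t<0$.
By \eqref{eq:height}, the face $a_0s^k\underline wA_{J'\setminus\{t\}}$ belongs to $\LL$, and it is contained in $a_0s^kA_{J'}$.
\end{proof}

\subsection{Cells of equal height}

\begin{lemma}\label{lem:critical}
Let $c'$ be a face of $c$ with $h(c')=h(c)$.
Then $c'$ is critical if and only if $c$ is critical.
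\end{lemma}

\begin{proof}
Let $J'\subsetneq J$ be their types.
We use induction on $|J|$.

Suppose that $c$ is critical, and let $a\in c'\cap\UU_m$.
Applying \eqref{eq:height} to the faces $aA_{J\setminus\{t\}}$ gives $y(a)\ge0$.
Applying it to $c'$ then gives $y_t(a)=0$ for $t\in J\setminus J'$.
Hence $x(c')=x(c)$, and $c'$ has no coface of smaller height by Lemma~\ref{lem:cofaces}.
Its faces are faces of $c$, so $c'$ is critical.

Suppose that $c'$ is critical and $c$ is not.
The cofaces of $c$ are cofaces of $c'$, so $\LL\ne\varnothing$.
By Lemma~\ref{lem:level}, there is a path of comparable cells in $\NN$ from $c'$ to $\LL$.
If a cell on this path is critical of height $h(c)$, then the next one also has height $h(c)$, and it is critical by induction.
So the path never reaches $\LL$, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:morse}}

\begin{proof}
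Let $\mathcal C_m\subseteq\PP_m$ be the subposet of critical cells.
Starting from $\mathcal C_m$, add the other cells by increasing height and, at a given height, by decreasing cardinality of the type.
Cells added at the same stage are incomparable.
By Lemma~\ref{lem:critical}, a critical cell comparable to a noncritical cell $c$ has height less than $h(c)$.
Therefore $c$ is attached along the join of two posets: its faces of height $<h(c)$, and its cofaces of height $\le h(c)$.
One of the two is contractible, by Lemmas~\ref{lem:cofaces} and~\ref{lem:lower}.
So the inclusion $\mathcal C_m\subseteq\PP_m$ is a homotopy equivalence.

The height is constant on the components of $\mathcal C_m$, and all cells of height zero are critical.
Hence the inclusion $\{h=0\}\subseteq\PP_m$ is a homotopy equivalence onto a union of components.

If $m<0$, then $\{h=0\}=\PP_{m+1}$.
Indeed, a cell that meets $\UU_{m+1}$ has harmonic vector zero.
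Conversely, let $c$ have height zero and type $J$, and let $a\in c\cap\UU_m$.
The weight of $b(a\Delta_J)$ is supported on $I_J$.
Since $a\Delta_Js^{-1}\in\UU_m$ for all $s\in J$, (L2) gives $\eps_i^*(b(a\Delta_J))=0$ for all $i\in I_J$.
So $b(a\Delta_J)=1$, that is, $a\Delta_J\in\UU_{m+1}$.

If $m=0$, then all $\kappa_s$ are positive, so every cell of height zero has type $\varnothing$.
These cells form a discrete set $\mathcal Z$, which contains every $a$ with $X\cdot a=X$.

Each inclusion in the chain $\mathcal Z\subseteq\PP_0\subseteq\PP_{-1}\subseteq\dotsb$ is thus a homotopy equivalence onto a union of components.
The same follows for $\mathcal Z\subseteq\PP$.
Since $\PP$ is connected, we conclude that $\mathcal Z=\{1\}$ and that $\PP$ is contractible.
\end{proof}

\section{Unitary representations of pure Artin groups}\label{sec:reps}

\subsection{From layers to the quantum group}
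Let $\OO$ be the localization of $\Q[q]$ at $q=1$, and let $\f^\vee=\bigoplus_b\OO\,G(b)$.
Recording all iterated derivatives $\partial_{i_r}\dotsm\partial_{i_1}z$ of weight zero embeds $\f$ in the quantum shuffle algebra \cite{Le}.
The lower global basis and the monomials in the $\theta_i$ have the same $\OO$-span.
By duality, $\f^\vee$ consists of the elements for which all these derivatives lie in $\OO$.
So $\f^\vee$ is an algebra, and $O^\vee=\f^\vee/(q-1)$ embeds in the ordinary shuffle algebra over $\Q$.
In particular, $O^\vee$ is a commutative domain.

Write $\{u,u'\}=(uu'-u'u)/(q-1)$.
Let $\f^\flat$ be the smallest $\OO$-subalgebra of $\f$ that contains the $\theta_i$ and is closed under this bracket.
It is graded and contained in $\f^\vee$, so it is free over $\OO$.
By the Leibniz rules, it is stable under $\partial_i$ and $\partial_i^*$.
If $\partial_i^{n+1}z=0$, then $\partial_i^n$ kills $z-\gamma\,\theta_i^n\partial_i^nz$ for a suitable unit $\gamma\in\OO$.
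This and the symmetric argument give
\begin{equation}\label{eq:flat}
\f^\flat=\bigoplus_n\theta_i^n\,(\f^\flat\cap\ker\partial_i)=\bigoplus_n(\f^\flat\cap\ker\partial_i^*)\,\theta_i^n.
\end{equation}
Put $U^\flat=(\f^\flat)^-\,\OO[K_i^{\pm1}]\,(\f^\flat)^+$.
This is a variant of the integral form of De Concini, Kac, and Procesi \cite{DKP}.

\begin{lemma}\label{lem:form}
$U^\flat$ is an $\OO$-subalgebra of $U$.
It is commutative modulo $q-1$ and stable under all $T_i^{\pm1}$.
\end{lemma}

\begin{proof}
Let $N$ be the set of $u\in U$ such that $uU^\flat$, $U^\flat u$, and $\{u,U^\flat\}$ are contained in $U^\flat$.
Then $N\subseteq U^\flat$.
By the Leibniz and Jacobi identities, $N$ is an $\OO$-subalgebra closed under the bracket.
It contains the $K_i^{\pm1}$.
It also contains the $\theta_i^\pm$, because $\{\theta_i^\pm,z^\mp\}$ is an $\OO$-linear combination of products of $K_i^{\pm1}$ with $(\partial_iz)^\mp$ and $(\partial_i^*z)^\mp$ \cite[3.1.6]{Lu}.
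Hence $N=U^\flat$, and this is the smallest subalgebra that is closed under the bracket and contains the $\theta_i^\pm$ and $K_i^{\pm1}$.
Since $\langle ij\rangle=(\theta_j\theta_i-\{\theta_i,\theta_j\})/(1+q)$, the automorphisms $T_i^{\pm1}$ send these generators into $U^\flat$.
\end{proof}

\begin{proposition}\label{prop:faithful}
If $a\in A$ fixes $E_\star\in U$, then $a=1$.
\end{proposition}

\begin{proof}
Let $O=\f^\flat/(q-1)$, and let $\overline U\cong O\otimes O$ be the quotient of $U^\flat$ by $q-1$ and the $K_i-1$.
We grade $\overline U$ by the total number of letters.
The $T_i$ act on $\overline U$, and $T_i$ exchanges $\theta_i^+$ and $\theta_i^-$ by (Q1).

By Lemma~\ref{lem:form} and the triangular decomposition, $\tau_i$ maps $\f^\flat\cap\ker\partial_i$ onto $\f^\flat\cap\ker\partial_i^*$.
By \eqref{eq:shift} and \eqref{eq:flat}, the $\OO$-module $\bigotimes_k\f^\flat\subseteq\fh$ is stable under $T_i^{\pm1}$.
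The same two formulas show that the linear map
\[
\pi\colon\bigotimes_k\f^\flat\to\overline U,\qquad
\prod_kz_k[k]\mapsto\prod_{k\text{ odd}}z_k^-\prod_{k\text{ even}}z_k^+
\]
commutes with every $T_i$.
It also preserves the number of letters.

Let $\bb=X\cdot a$.
By Lemma~\ref{lem:leading}, the homogeneous part of $\theta_\star[0]\cdot a$ with the most letters is $M(\bb)$.
The image of $\pi M(\bb)$ in $O^\vee\otimes O^\vee$ is
\[ \prod_{k\text{ odd}}G(b_k)\otimes\prod_{k\text{ even}}G(b_k), \]
which is nonzero because $O^\vee$ is a domain.
On the other hand, $\pi(\theta_\star[0]\cdot a)=\theta_\star^+\cdot a=\theta_\star^+$.
So $\bb$ has a single letter.
By (L1), this is the letter $\star$ in layer $0$.
Thus $X\cdot a=X$, and $a=1$ by Theorem~\ref{thm:morse}.
\end{proof}

\subsection{Weight spaces}
For a dominant integral weight $\lambda$, let $V_\lambda$ be the simple $U$-module with highest weight vector $v_\lambda$ of weight $\lambda$.
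Its weight spaces $V_\lambda[\mu]$ are finite-dimensional.
We recall three standard facts.

\begin{enumerate}[(V1)]
\item There are operators $T_i\colon V_\lambda[\mu]\to V_\lambda[s_i\mu]$ that satisfy the braid relations and $T_i(uv)=T_i(u)T_i(v)$. They and their inverses preserve the $\Q[q^{\pm1}]$-form generated from $v_\lambda$ by the divided powers $F_i^{(j)}$. If $E_i\eta=0$ and the weight $\mu'$ of $\eta$ has $(\mu',\alpha_i)=j+l$, then
\[ T_i(F_i^{(j)}\eta)=(-q)^{-l}q^{-jl}F_i^{(l)}\eta \]
\cite[Chapters 5, 37, and 39]{Lu}.
\item At $q=1$, this form becomes the simple highest weight module of the Kac--Moody algebra \cite[Chapter 33]{Lu}. Its contravariant form is positive definite, and its weights satisfy $(\mu,\mu)\le(\lambda,\lambda)$ \cite[11.4 and 11.7]{Kac}.
\item $V_\lambda$ has a crystal lattice $\Lambda$ over the local ring of $q=0$. It is graded by weight, and $\Lambda=\bigoplus_jF_i^{(j)}(\Lambda\cap\ker E_i)$ for every $i$ \cite{K91}.
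\end{enumerate}

An element $u\in U$ that kills every $V_\lambda$ is zero.
Indeed, suppose that $u=\sum_nu_nz_n^+\ne0$, where the $z_n\in\f$ are homogeneous and linearly independent, and $0\ne u_n\in\f^-\,\Q(q)[K_i^{\pm1}]$.
Let $z_1$ have minimal weight among them.
If all $(\lambda,\alpha_i)$ are large, the simple module $V_\lambda$ agrees with the Verma module in the relevant weights.
So there is a vector $v$ with $z_n^+v=\delta_{n1}v_\lambda$.
Then $u_1v_\lambda=0$ for all large $\lambda$, which gives the contradiction $u_1=0$.

Below, Hermitian forms over $\Q[q^{\pm1}]$ refer to the involution $q\mapsto q^{-1}$.
Fix an extension $\val$ of the $q$-adic valuation to an algebraic closure of $\Q(q)$.

\begin{theorem}\label{thm:reps}
There is a family of representations $\rho\colon P\to\GL_n(\Q[q^{\pm1}])$, with $n$ depending on $\rho$, that has the following properties.
\begin{enumerate}[(a)]
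\item The intersection of the kernels is trivial.
\item Each $\rho$ is trivial at $q=1$.
\item Each $\rho$ preserves a Hermitian form that is positive definite at $q=1$.
\item For each $\rho$ there is a constant $c_\rho$ such that $|\val\zeta|\le c_\rho\,\ell(g)$ for every $g\in P$ and every eigenvalue $\zeta$ of $\rho(g)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first attach integers $\nu_\gamma$, indexed by the real roots $\gamma$, to a word in the $T_i^{\pm1}$.
Apply the letters one at a time, and let $w$ be the Weyl group element of those already applied.
A letter $T_i$ adds $1$ to $\nu_{w^{-1}\alpha_i}$, and a letter $T_i^{-1}$ subtracts $1$ from $\nu_{-w^{-1}\alpha_i}$.
Cancellations and braid relations do not change these integers.
They define homomorphisms $\nu_\gamma\colon P\to\Z$ with $|\nu_\gamma(g)|\le|I|\,\ell(g)$.

Now replace $T_i$ on $V_\lambda[\mu]$ with $\widetilde T_i=(-q)^{\max((\mu,\alpha_i),0)}T_i$.
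This multiplies the action of a word on $V_\lambda[\mu]$ by the power of $-q$ with exponent $\sum_\gamma\nu_\gamma\max((\mu,\gamma),0)$.
So the $\widetilde T_i$ also satisfy the braid relations.
In the notation of (V1),
\begin{equation}\label{eq:normalized}
\widetilde T_i(F_i^{(j)}\eta)=(-q)^{-\min(j,l)}q^{-jl}F_i^{(l)}\eta.
\end{equation}
The group $P$ is normally generated by the squares of the generators of $A$, so it preserves every weight space.
Our family consists of its actions on the $V_\lambda[\mu]$ through the $\widetilde T_i$, written on row vectors, together with the characters $q^{\nu_\gamma}$.
The characters clearly satisfy (b), (c), and (d).

(a) An element $g$ of all the kernels has $\nu_\gamma(g)=0$ for all $\gamma$.
So it also acts trivially on every $V_\lambda$ through the $T_i$.
Then $E_\star\cdot g-E_\star$ kills every $V_\lambda$, and $g=1$ by Proposition~\ref{prop:faithful}.

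(b) By \eqref{eq:normalized}, the operator $\widetilde T_i^2$ acts on each isotypic summand of a weight space, for the subalgebra generated by $E_i$, $F_i$, and $K_i^{\pm1}$, by an even power of $q$.
The projections onto these summands are regular at $q=1$, since the eigenvalues of $F_iE_i$ remain distinct there.
So $\widetilde T_i^2=1$ at $q=1$.

(c) The algebra $U$ has an anti-involution that sends $q$ to $q^{-1}$, inverts the $K_i$, and exchanges $E_i$ with $F_i$.
Consider the corresponding contravariant Hermitian form on $V_\lambda$, with $\langle v_\lambda,v_\lambda\rangle=1$.
It is defined over $\Q[q^{\pm1}]$, and it is positive definite at $q=1$ by (V2).
For vectors $\eta,\eta'$ as in (V1), the product $\langle F_i^{(j)}\eta,F_i^{(j')}\eta'\rangle$ vanishes unless $j=j'$.
In that case it is $\genfrac{[}{]}{0pt}{}{j+l}{j}\langle\eta,\eta'\rangle$.
This quantum binomial coefficient is symmetric in $j$ and $l$, so $\widetilde T_i$ is an isometry.

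(d) Let $N=(\lambda,\lambda)-(\mu,\mu)$.
Suppose that the weight of $F_i^{(j)}\eta$ lies in the Weyl group orbit of $\mu$, and let $\mu'$ be the weight of $\eta$.
By (V2),
\[ jl+\min(j,l)\le2jl=(\mu',\mu')-(\mu,\mu)\le N. \]
By (V3), each $\widetilde T_i^{\pm1}$ maps $\Lambda$ into $q^{-N}\Lambda$ in all the weights of this orbit.
Hence $\rho(g)^{\pm1}$ maps $\Lambda\cap V_\lambda[\mu]$ into its multiple by $q^{-N|I|\ell(g)}$, and this bounds the eigenvalues.
\end{proof}

We enlarge the family to include finite direct sums, which have the same properties.
If we specialize $q$ to a transcendental number on the unit circle close to $1$, then (c) shows that each $\rho(P)$ embeds in a compact unitary group.
By (b), each $\rho(g)$ has a logarithm with entries in $\Q[[q-1]]$.
In particular, $\rho(P)$ is torsion-free.

\section{Consequences for subgroups of Artin groups}\label{sec:consequences}

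We start with Main Theorem~\ref{main2}.
Note that a group contains $F_2$ as soon as one of its quotients does.

\begin{theorem}\label{thm:pure}
A subgroup $H\subseteq P$ that does not contain $F_2$ is abelian.
\end{theorem}

\begin{proof}
Let $\rho$ belong to the family of Theorem~\ref{thm:reps}.
By Tits' theorem \cite{Ti}, the group $\rho(H)$ is virtually solvable.
Its closure in a unitary group is a compact Lie group whose identity component is solvable, and hence a torus.
So for $g,g'\in H$ there is $k\ge1$ such that $\rho(g)^k$ and $\rho(g')^k$ commute.
Since $\rho(g)=\exp(\frac1k\log\rho(g)^k)$ over $\Q[[q-1]]$, and likewise for $g'$, the matrices $\rho(g)$ and $\rho(g')$ commute.
This holds for every $\rho$, so $g$ and $g'$ commute.
\end{proof}

To pass from $P$ to $A$, we use translation numbers in the manner of Gersten and Short \cite{GS}.
Put $t(g)=\lim_k\ell(g^k)/k$.
This is invariant under conjugation in $A$, and $t(g)\le\ell(g)$.

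\begin{lemma}\label{lem:abelian}
Let $N\subseteq P$ be abelian.
There are an injective homomorphism $\omega\colon N\to\Z^n$ and a constant $c$ such that $\|\omega(g)\|\le c\,t(g)$ for all $g\in N$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:morse} and Section~\ref{sec:artin}, the group $A$ has cohomological dimension $r(W)$.
So $N$ is torsion-free of rank at most $r(W)$.
Choose $\rho$ such that $N\cap\ker\rho$ has minimal rank.
This intersection is trivial: otherwise we could lower its rank by adding a summand to $\rho$, since the images of $P$ are torsion-free.

Triangularize $\rho(N)$ over the algebraic closure of $\Q(q)$, and let $\chi_1,\dots,\chi_n$ be the diagonal characters.
Each $\chi_j(g)$ has degree at most $n$ over $\Q(q)$.
So $\omega=(n!\val\chi_j)_j$ is a homomorphism to $\Z^n$.
The inequality follows by applying Theorem~\ref{thm:reps}(d) to the powers of $g$.

Suppose that $\omega(g)=0$.
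Then the characteristic polynomials of $\rho(g)$ and $\rho(g)^{-1}$ have coefficients in $\Q[q]$.
By Theorem~\ref{thm:reps}(c), they are exchanged by $q\mapsto q^{-1}$, so their coefficients are constant.
Setting $q=1$ shows that $\rho(g)$ is unipotent.
A unipotent element of a compact unitary group is trivial, and therefore $g=1$.
\end{proof}

The next two theorems give Main Theorem~\ref{main1}.

\begin{theorem}\label{thm:tits}
A subgroup $H\subseteq A$ that does not contain $F_2$ has a finite-index subgroup isomorphic to $\Z^k$, where $k\le r(W)$.
\end{theorem}

\begin{proof}
The image of $H$ in the linear group $W$ is virtually solvable by Tits' theorem.
Since $W$ acts properly and cocompactly on a CAT(0) space \cite{Mo}, this image is finitely generated and virtually abelian \cite[II.7.8]{BH}.
The kernel $N=H\cap P$ is abelian by Theorem~\ref{thm:pure}, and finitely generated by Lemma~\ref{lem:abelian}.
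In particular, $H$ is finitely generated.

By Lemma~\ref{lem:abelian}, only finitely many elements of $N$ have a given translation number.
So $H$ acts on $N$ with finite orbits.
Hence there is a finite-index subgroup $H_1\subseteq H$ that centralizes $N$ and has abelian image in $W$.
For $g,g'\in H_1$, the commutator $z=[g,g']$ lies in $N$ and commutes with both.
Then $z^{j^2}=[g^j,g'^{\,j}]$ for all $j$, so $t(z)=0$ and $z=1$.
Thus $H_1$ is abelian.
It is free abelian of rank at most $r(W)$, by the value of the cohomological dimension.
\end{proof}

\begin{theorem}\label{thm:undistorted}
Every virtually abelian subgroup $H\subseteq A$ is undistorted.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:tits}, we can pass to a finite-index subgroup and assume that $H=N\times N'$ is free abelian of finite rank, where $N\subseteq P$ and $N'$ embeds in $W$.
Fix norms on $N$ and $N'$, and let $g\in N$ and $g'\in N'$.
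Abelian subgroups of $W$ are undistorted, by the flat torus theorem \cite[II.7.1]{BH}.
Projecting to $W$ therefore bounds $\|g'\|$ by a constant times $\ell(gg')$.
By Lemma~\ref{lem:abelian}, the norm $\|g\|$ is bounded by a constant times $\ell(g)\le\ell(gg')+\ell(g')$.
Hence it too is bounded by a constant times $\ell(gg')$.
\end{proof}

\begin{corollary}
Let $A$ be any Artin group of finite rank.
\begin{enumerate}[(i)]
\item Every subgroup that is amenable, or satisfies a nontrivial law, is finitely generated and virtually abelian.
\item Every finitely generated subgroup has polynomial or exponential growth.
\item If $g\ne1$ and $g^k$ is conjugate to $g^l$, then $|k|=|l|$. In particular, $A$ contains no Baumslag--Solitar group $BS(k,l)$ with $|k|\ne|l|$.
\end{enumerate}
\end{corollary}

\begin{proof}
Parts (i) and (ii) follow from Theorem~\ref{thm:tits}.
For (iii), the group $A$ is torsion-free, so $t(g)>0$ by Theorem~\ref{thm:undistorted}.
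Now compare $t(g^k)=|k|\,t(g)$ with $t(g^l)=|l|\,t(g)$.
\end{proof}

\end{document}
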